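\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ee}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

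\begin{document}

\title{The Multifractal Formalism for SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the points of a chordal SLE$_\kappa$ curve by the joint statistics, over all small scales, of the rescaled curve, uniformizing map and driving function. For every $\kappa>0$ we prove that almost surely, and simultaneously for all such statistics, the Hausdorff dimension of the corresponding set equals its expectation dimension. For $\kappa>4$ the same holds for boundary collisions. When the statistics come from a self-similar driving function, the dimension is one minus a relative entropy, divided by a Lyapunov exponent. The main tool is a deterministic gluing lemma for Loewner chains, which reduces the correlation estimate to the independence of Brownian increments. We also find the dimension of the set of boundary collisions that leave a Euclidean sector free.
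\end{abstract}

\section{Introduction}

The Schramm--Loewner evolution (SLE$_\kappa$) is a family of random planar curves that describe the interfaces of critical lattice models. Such a curve looks different at different points, and multifractal analysis asks for the Hausdorff dimension of the set of points with a given local behavior. A first-moment computation suggests an answer, the expectation dimension. The predictions of Duplantier \cite{Dup} and of Duplantier and Binder \cite{DB} are of this kind. That the expectation dimension is also the almost sure dimension has been proved for several particular quantities, each time by a correlation estimate designed for that quantity. Here we prove it for all local statistics at once.

A deterministic example indicates what a local behavior should mean. A large multiple of $\sqrt{1-t}$ drives a curve that meets the real line at a definite angle \cite{LMR}: if we zoom in on the collision, what we see converges. When we zoom in on SLE, what we see keeps fluctuating. Alberts, Binder and Viklund \cite{ABV} therefore replaced the angle by one average over scales, the decay rate of a derivative. We will keep the whole distribution, over scales, of what is seen.

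Let $a=2/\kappa$ and let $B$ be a standard Brownian motion. The centered SLE$_\kappa$ maps solve
\[
dh_t(z)=\frac{a}{h_t(z)}\,dt-dB_t,\qquad h_0(z)=z.
\]
The inverse $f_t=h_t^{-1}$ extends continuously to $\overline\H$, and $\gamma(t)=f_t(0)$ is the SLE curve \cite{RS,LSW2}. We set $B_t=\gamma(t)=0$ for $t<0$.

A \emph{picture} is a triple $X=(w,\Gamma,F)$ of continuous maps $w:\R\to\R$, $\Gamma:\R\to\C$ and $F:\overline\H\to\C$, all vanishing at $0$, with $F$ univalent in $\H$ and $F'(i)=1$. The space $\cX$ of pictures carries the topology of locally uniform convergence. The picture of SLE at time $t$ is
\begin{equation}\label{picture}
X_t=\left(B_{t+\cdot}-B_t,\ \frac{\gamma(t+\cdot)-\gamma(t)}{f_t'(i)},\ \frac{f_t-\gamma(t)}{f_t'(i)}\right).
\end{equation}
We zoom in, and average over scales, by setting
\[
S_\sigma X=\left(\frac{w(y^2\cdot)}{y},\ \frac{\Gamma(y^2\cdot)}{yF'(iy)},\ \frac{F(y\,\cdot)}{yF'(iy)}\right),\quad y=e^{-\sigma/2},
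\qquad L_s(X)=\frac1s\int_0^s\delta_{S_\sigma X}\,d\sigma .
\]
Fix a complete metric on $\cX$ bounded by $1$, and let $d$ be the associated Wasserstein distance, which metrizes weak convergence. Any limit of $L_s(X)$ as $s\to\infty$ belongs to the set $\cM$ of $S$-invariant probability measures. The \emph{Lyapunov exponent} of $m\in\cM$ is
\[
\chi(m)=\int\psi\,dm,\qquad \psi(X)=\tfrac12\bigl(1+\Re(iF''(i))\bigr).
\]
It is always positive (Lemma~\ref{lem:chi}).

We treat two cases in parallel. In the \emph{interior case}, $\kappa>0$ and $\cT_K=\{t:\Im\gamma(t)\ge1/K\}$. In the \emph{boundary case}, $\kappa>4$ and $\cT_K=\{T_x:x\ge1/K\}$, where $T_x$ is the time at which $h_t(x)$ reaches $0$. We call the times $T_x$, $x>0$, \emph{collision times}. In both cases we put $\cT=\bigcup_K\cT_K$ and, for $\cA\subset\cM$,
\[
\Theta(\cA)=\{t\in\cT:\ L_s(X_t)\text{ converges to an element of }\cA\text{ as }s\to\infty\}.
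\]
The \emph{one-point exponent} of $m$, which depends on the case, is
\begin{equation}\label{rate}
I(m)=\sup_{\ee>0}\ \inf_{K}\ \liminf_{s\to\infty,\ s\in\mathbb N}\ -\frac1s\log\PP\left\{\exists\, t\in[1,1+e^{-s}]\cap\cT_K:\ d(L_s(X_t),m)<\ee\right\}.
\end{equation}
Thus about $e^{(1-I(m))s}$ time intervals of length $e^{-s}$ are expected to show the statistics $m$. Each corresponds to the spatial scale $e^{-\chi(m)s}$, so the expectation dimension is $(1-I(m))/\chi(m)$.

\begin{theorem}\label{thm:main}
In both the interior and the boundary case, the following holds almost surely. For every non-empty $\cA\subset\cM$,
\[
\hdim\gamma(\Theta(\cA))=\sup_{m\in\cA}\frac{(1-I(m))^+}{\chi(m)},
\]
and $\Theta(\{m\})=\emptyset$ for every $m$ with $I(m)>1$.
\end{theorem}

\begin{remark}
The null set does not depend on $\cA$. Taking $\cA=\{m:\int\Phi\,dm=c\}$ gives, for all $c$ at once, the spectrum of any bounded continuous vector-valued observable $\Phi$. Examples are the derivative exponent and the winding rate at the tip. But $\Phi$ may depend on both the past and the future of the curve, and it may be a Euclidean quantity with no conformal covariance and no associated martingale. The theorem concerns times at which $L_s(X_t)$ converges, and it does not decide whether $\Theta(\{m\})$ is empty when $I(m)=1$.
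\end{remark}

We have no formula for $I$ on all of $\cM$, but we can evaluate it for statistics produced by a self-similar driving function. Let $Q$ be a law on continuous $w:\R\to\R$, $w(0)=0$, that is invariant and ergodic under Brownian scaling. Let $D_s(Q)$ be the relative entropy, with respect to Wiener measure, of the law of the increments of $w$ on the two intervals $\pm[e^{-s},1]$. It is superadditive in $s$, and we put $\cH(Q)=\lim_{s\to\infty}D_s(Q)/s$.

Write $f_{u,u'}$ for the inverse centered Loewner map driven by $w$ on $[u,u']$. We call $Q$ \emph{admissible} if $Q$-almost surely:
\begin{enumerate}[(i)]
\item the chain started at time $-1$ is generated by a curve, and $f_{-1,u}\to f_{-1,0}$ locally uniformly on $\overline\H$ as $u\uparrow0$ (so no bubble is closed at time $0$);
\item in the interior case, the tip $z_*=f_{-1,0}(0)$ lies in $\H$; in the boundary case, $z_*>0$ and some point of $(0,z_*)$ stays positive forever when the Loewner flow is run backward from time $-1$.
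\end{enumerate}

\begin{theorem}\label{thm:entropy}
Let $Q$ be admissible, and let $X$ be the picture at time $0$ of the chain started at time $-1$. Then $L_s(X)$ converges in $Q$-probability to some $m_Q\in\cM$. Almost surely, the SLE$_\kappa$ curve satisfies
\begin{equation}\label{formula}
\hdim\gamma(\Theta(\{m_Q\}))=\frac{(1-\cH(Q))^+}{\frac12-a\,\E_Q\left[\Re z_*^{-2}\right]} .
\end{equation}
\end{theorem}

\begin{remark}
The following formal computation is only a consistency check. Let $z$ be a Bessel process of dimension $3-2a+2\nu$ started at $0$, with $\nu>2a-1/2$. Put $w(-u)=-z_u-\int_0^u a\,dr/z_r$ for $u\geq0$, and let the future of $w$ be an independent Brownian motion. With $z_*=z_1$ one finds $\E z_*^{-2}=1/(1-2a+2\nu)$ and $\cH=\frac12(1+\nu)^2\,\E z_*^{-2}$. The ratio $(1-\cH)/(\frac12-a\E z_*^{-2})$ is then $1-\nu^2/(1-4a+2\nu)$. This is the spectrum $d(\beta)$ of \cite{ABV} at $\beta=2a/(1-4a+2\nu)$.
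\end{remark}

A Euclidean angle is a constraint at every small scale, and averages over scales cannot express it. Our last result treats such angles at the boundary. For $\theta\in(0,\pi)$ let $\Sigma_x=\{x+re^{i\varphi}:r>0,\ 0\le\varphi<\theta\}$ and
\[
V_\theta=\{x>0:\ \gamma(T_x)=x\ \text{ and }\ \gamma[t,T_x]\cap\Sigma_x=\emptyset\text{ for some }t<T_x\}.
\]
Let $p_\theta(\ee)$ be the probability that $\gamma$ comes within distance $\ee$ of $1$ before it enters $\Sigma_1$.

\begin{theorem}\label{thm:angle}
Let $\kappa>4$ and $\theta\in(0,\pi)$. The limit $\lambda(\theta)=\lim_{\ee\to0}\log p_\theta(\ee)/\log\ee$ exists in $[0,\infty]$. Almost surely $\hdim V_\theta=(1-\lambda(\theta))^+$, and $V_\theta=\emptyset$ if $\lambda(\theta)>1$. As $\theta\to0$ the dimension tends to $\min\{2-8/\kappa,1\}$. For $\kappa=6$,
\[
\lambda(\theta)=\frac{\pi}{3(\pi-\theta)},
\]
so the critical angle is $2\pi/3$.
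\end{theorem}

\begin{remark}
We outline the proof of the lower bound in Theorem~\ref{thm:main}. The event in \eqref{rate} supplies many driving functions that show the statistics $m$ over $n$ scales. We prove that these statistics are essentially unchanged if the driving function is replaced very near the marked time, and also far from it, and we never need to know what the event looks like. We may therefore ask that $B$ follow such a function on each of a sequence of disjoint annuli around $t$. These requirements are independent, so their correlations are easy to estimate. This gives a set of times of the right dimension, and a conformal radius argument transfers the dimension to the curve.
\end{remark}

The dimension of the curve was found by Beffara \cite{Bef}. Almost sure spectra were obtained at the tip by Johansson Viklund and Lawler \cite{JL}, in the bulk by Gwynne, Miller and Sun \cite{GMS}, and at the boundary in \cite{ABV} and, for SLE$_\kappa(\rho)$, by Schoug \cite{Sch}. These papers treat one exponent, one value at a time. They start from explicit martingales, and they estimate correlations with the Loewner flow or with imaginary geometry. They also compute their spectra in closed form, and we do not repeat those computations. Our passage from times to points is a version of the one in \cite{JL}. Pictures are an adaptation of the scenery flow, see \cite{Ho}, and $\cH$ is the entropy of Donsker and Varadhan \cite{DV}. Concatenating blocks with prescribed statistics is a standard device in dynamics \cite{PS}, and simultaneous spectra are known for branching random walks \cite{AB}. Theorem~\ref{thm:angle} is a relative of Evans's theorem on Brownian cone points \cite{Ev}. For SLE$_6$ in Euclidean wedges see \cite{Dub}.

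Constants $c,C$ may change from line to line. We write $\D(z,r)$ for the open disc and $\osc_J w$ for the oscillation of $w$ on $J$, and we put $\hdim\emptyset=0$. All sets of paths defined below are analytic, hence measurable after completion.

\section{Schramm--Loewner evolution}

\subsection{The Loewner flow}
For continuous $w$ and $u\le u'$, the map $f_{u,u'}=f^w_{u,u'}:\H\to\H$ sends $z_{u'}$ to $z_u$, where $z$ solves $dz_r=(a/z_r)\,dr-dw(r)$. It is univalent and depends only on the increments of $w$ on $[u,u']$. We have $f_{u,u''}=f_{u,u'}\circ f_{u',u''}$ and $f_t=f^B_{0,t}$. The estimates
\begin{equation}\label{basic}
|f_{u,u'}(z)-z|\le C\bigl(\osc_{[u,u']}w+\sqrt{u'-u}\bigr),\qquad
\Im z\le\Im f_{u,u'}(z)\le\sqrt{(\Im z)^2+2a(u'-u)}
\end{equation}
are standard \cite[Chapters 3 and 4]{Law}.

We say that $\xi>0$ \emph{survives from $u'$ to $u$} if the solution with $z_{u'}=\xi$ is positive on $[u,u']$. It then \emph{arrives} at $z_u$, and
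\begin{equation}\label{real}
z_u\le\xi+w(u')-w(u).
\end{equation}
All larger points survive too and keep their order. By reflection, $f_{u,u'}$ is then univalent in $\C\setminus(-\infty,\xi]$.

Let $\kappa>4$. Then $T_x$ is finite, and it is the first time $\gamma$ meets $[x,\infty)$. The map $h_t$ sends $\{x>0:T_x>t\}$ onto $(O_t,\infty)$, where $O$ is a reflected Bessel process \cite[Section 2]{ABV}. In the boundary case let $\cZ$ be the zero set of $O$. It is closed and unbounded, and it contains all collision times. If $t\in\cZ$, every positive point survives from $t$ to $0$. In the interior case we put $\cZ=[0,\infty)$.

\subsection{The Lyapunov exponent}
The function $\psi$ is continuous, and it is bounded by the distortion theorem. For a picture $X$ put $v(\sigma)=y|F'(iy)|$, where $y=e^{-\sigma/2}$. Differentiating gives
\begin{equation}\label{cocycle}
-\log v(s)=\int_0^s\psi(S_\sigma X)\,d\sigma .
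\end{equation}
If the third component of $S_\sigma X$ has modulus at most $1/2$ on $\{|z|\le\varrho\}$, then by Cauchy's estimate
\begin{equation}\label{halve}
v(\sigma')\le v(\sigma)/2\qquad\text{for all }\sigma'\ge\sigma+2\log(2/\varrho).
\end{equation}

\begin{lemma}\label{lem:chi}
We have $\chi(m)>0$ for every $m\in\cM$.
\end{lemma}
\begin{proof}
Every picture satisfies $|F|\le1/2$ on $\{|z|\le1/k\}$ for some $k$. By the ergodic theorem, for $m$-almost every $X$ there is $\varrho$ such that \eqref{halve} applies to a set of $\sigma$ of positive density. By \eqref{cocycle}, the ergodic average of $\psi$ is therefore positive almost everywhere.
\end{proof}

\subsection{From times to points}
Put $v_t(y)=y|f_t'(iy)|$. If $L_s(X_t)\to m$, then $\log v_t(y)/\log y^2\to\chi(m)$ as $y\to0$, by \eqref{cocycle}.

\begin{lemma}\label{lem:transfer}
Almost surely the following holds for all $\chi>0$ and all $E\subset(0,\infty)$. If for every $t\in E$ we have $\liminf_{y\to0}\log v_t(y)/\log y^2\ge\chi$, then $\hdim\gamma(E)\le\chi^{-1}\hdim E$. If the limit exists and equals $\chi$ for every $t\in E$, then equality holds.
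\end{lemma}
\begin{proof}
The only probabilistic input is L\'evy's modulus of continuity. Fix $\delta\in(0,\chi)$. By countable stability we may assume that $E$ is bounded and that $v_t(y)\le y^{2\chi-\delta}$ for all $t\in E$ and $y\le y_0$. Integrating,
\begin{equation}\label{tip}
|\gamma(t)-f_t(iy)|\le Cy^{2\chi-\delta}.
\end{equation}
Let $t$ and $t'=t+y^2$ lie in $E$, with $y$ small. Then $f_{t'}(iy)=f_t(\zeta)$, where $\Im\zeta\ge y$ and $|\zeta|\le y\log(1/y)$ by \eqref{basic}. The distortion theorem gives $|f_t(\zeta)-f_t(iy)|\le(\log(1/y))^Cv_t(y)$. So $\gamma$ is H\"older with exponent $\chi-\delta$ on $E$, which proves the first claim.

For the second claim we may also assume $v_t(y)\ge y^{2\chi+\delta}$. Take a disc of radius $y^{2\chi}$. Let $t_1<\dots<t_N$ be times in $E$, at mutual distance at least $y^2$, at which $\gamma$ is in this disc. The sets $U_j=f_{t_j}(\D(iy,y/2))$ have area at least $cy^{4\chi+2\delta}$. By \eqref{tip} they all lie in one disc of radius $Cy^{2\chi-\delta}$.

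To bound their overlap we use $\Upsilon_t(z)=\Im h_t(z)/|h_t'(z)|$, which satisfies
\[
\partial_t\log\Upsilon_t(z)=-2a\,(\Im h_t(z))^2/|h_t(z)|^4 .
\]
If $z\in U_j$, then $\Upsilon_{t_j}(z)$ is comparable to $v_{t_j}(y)$. For $t\in[t_j,t_j+cy^2]$ we have $\Im h_t(z)\ge y/4$ and $|h_t(z)|\le y\log(1/y)$. So $\log\Upsilon_t(z)$ drops by at least $c(\log(1/y))^{-4}$ on this interval. Hence $z$ lies in at most $C(\log(1/y))^5$ of the sets $U_j$.

Comparing areas gives $N\le y^{-5\delta}$ for small $y$. The times in $E$ that are mapped into the disc are therefore covered by $y^{-5\delta}$ intervals of length $2y^2$. It follows that $\hdim E\le\chi\hdim\gamma(E)+3\delta$.
\end{proof}

\section{First-moment estimates}

\subsection{Models}
Fix $m\in\cM$. For an integer $n$ we write $r=e^{-n}$. An \emph{$(n,\ee,K)$-model} consists of a continuous path $w$ with $w(0)=0$ and a time $\tau\in[-2r,-r]$. We require that the chain $\phi_u=f^w_{-1,u}$ be generated by a curve $\gamma^w$, and that:
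\begin{enumerate}[(a)]
\item the picture $X^w_\tau$ of this chain at time $\tau$, defined as in \eqref{picture}, satisfies $d(L_n(X^w_\tau),m)<\ee$;
\item $|w|\le n$ on $[-1,1]$, and $\osc_{[-2r,r]}w\le K\sqrt r$;
\item in the interior case, $\Im\gamma^w(\tau)\ge1/K$; in the boundary case, $\Re\gamma^w(\tau)\ge1/K$, and the point $K\sqrt r$ survives from $-r$ to $-1$ and arrives in $[1/K,\infty)$.
\end{enumerate}
Let $W(n,\ee,K)$ be the probability that the increments of a Brownian motion on $\pm[r,1]$ are those of some $(n,\ee,K)$-model. We say that $m$ has \emph{cost at most $\alpha$} if for every $\ee>0$ there is $K$ such that $W(n,\ee,K)\ge e^{-(\alpha+\ee)n}$ for infinitely many $n$.

\begin{lemma}\label{lem:cost}
If $I(m)<\infty$, then $m$ has cost at most $I(m)$.
\end{lemma}
\begin{proof}
Given $\ee$, take $\ee_1>0$ much smaller. Choose $\Lambda$ such that the open set $\{\sup_{[-10,10]}|w|<\Lambda\}\subset\cX$ has mass greater than $1-\ee_1$ for $m$. The same then holds for all measures within some distance $\ee_2\le\ee_1$ of $m$. For some $K$ and infinitely many $s$, the event in \eqref{rate}, with $\ee_2$ in place of $\ee$, has probability at least $e^{-(I(m)+\ee_1)s}$.

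On this event $S_\sigma X_t$ lies in the open set for some $\sigma\in[(1-\ee_1)s,s]$. With probability at least $e^{-(I(m)+\ee_1)s}/s$ this happens with one fixed value of $n=\lceil\sigma\rceil$. In that case $\osc_{[t-10r,t+10r]}B\le4\Lambda\sqrt r$. Put
\[
b=1-2r,\qquad w(u)=\sqrt b\,\bigl(B_{(1+u)/b}-B_{1/b}\bigr),\qquad \tau=bt-1\in[-2r,-r].
\]
Then $w$ is a Brownian motion on $[-1,1]$, and $X^w_\tau=S_{\log b}X_t$. So (a) holds for large $s$. After we enlarge $K$, independently of $s$, condition (b) holds outside an event of probability $O(e^{-n^2/2})$. Condition (c) is clear in the interior case.

In the boundary case, the oscillation bound shows that $K\sqrt r$ survives from $-r$ to $\tau$ if $K$ is large. Since $\tau$ is a collision time, this point then survives to $-1$ and arrives to the right of $\gamma^w(\tau)$, and (c) follows. Finally $n\ge(1-\ee_1)s$, so $W(n,\ee,K)\geq e^{-(I(m)+\ee)n}$ if $\ee_1$ is small and $s$ is large.
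\end{proof}

\subsection{Gluing}
The curve does not depend continuously on the driving function. The next lemma shows that its statistics are nevertheless stable under the changes we need. The lemma is deterministic.

\begin{lemma}\label{lem:glue}
Let $m\in\cM$ and $\delta>0$. There is $\ee>0$ such that for every $K$, all sufficiently large $n$, and all $t,R>0$, each of the following conditions implies $d(L_n(S_{-\log R}X_t),m)<6\delta$.
\begin{enumerate}[(i)]
\item There is $t'\geq 0$ with $0\le t-t'\le Re^{-n}$ and $d(L_n(S_{-\log R}X_{t'}),m)<\ee$.
\item We have $R\le t$, and there is an $(n,\ee,K)$-model $(w,\tau)$ with the following properties. The path $\tilde w(u)=R^{-1/2}(B_{t+Ru}-B_t)$ has the same increments as $w$ on $\pm[r,1]$, and $|\tilde w|\le n^2\sqrt r$ on $[-r,r]$. The map $G(z)=f_{t-R}(\sqrt R\,z)$ extends univalently to $\H\cup\D(\gamma^w(\tau),1/(2K))$.
\end{enumerate}
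\end{lemma}
\begin{proof}
\emph{Good scales.} Choose $M\ge2$ and $\eta_0\in(0,1)$ such that two pictures are within distance $\delta$ whenever their components differ by at most $\eta_0$ for $|u|,|z|\le M$. Let $C_1$ be a large constant. Given $\Lambda\ge1$, put $M'=C_1(M+\Lambda)$ and $\eta=\eta_0/(C_1\Lambda)$. For $\varrho'\le\varrho\le\eta$, let $\cU$ be the open set of pictures such that:
\begin{itemize}
\item $|w|,|\Gamma|<\Lambda$ on $[-2M,2M]$, and $|F|<\Lambda$ on $\{|z|\le M\}$;
\item $\Gamma$ on $[-2M,2M]$ and $F$ on $\{|z|\le M'\}$ vary by less than $\eta$ over distances at most $\varrho$;
\item $w$ on $[-2M,2M]$ varies by less than $\varrho/C_1$ over distances at most $\varrho'$.
\end{itemize}
Choosing $\Lambda$, $\varrho$ and $\varrho'$ in this order, we get $m(\cU)>1-\delta$. Take $\ee<\delta$ such that the same inequality holds for all measures within $\ee$ of $m$. Let $X$ denote $S_{-\log R}X_{t'}$ in (i) and $X^w_\tau$ in (ii). Call $\sigma\in[0,n]$ \emph{good} if $S_\sigma X\in\cU$. The other values of $\sigma$ have measure less than $\delta n$.

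It suffices to show that, for every good $\sigma\in[2\delta n,n-\sqrt n]$, the picture $S_{\sigma-\log R}X_t$ is within distance $\delta$ of $S_\sigma X$. For the last two components it is enough to get within $3\eta$ after applying one affine map of $\C$ to both. Indeed, by Cauchy's estimate, restoring the normalization $F(0)=0$, $F'(i)=1$ then adds an error $O(\Lambda\eta)$. Write $y=e^{-\sigma/2}$.

\emph{Condition (i).} We have $f_t=f_{t'}\circ f_{t',t}$ and $t-t'\le e^{-\sqrt n}Ry^2$. By \eqref{basic} and the last property of $\cU$, the map $f_{t',t}$ moves points by at most $\varrho\sqrt R\,y$. The other two components are only shifted in time. So the claim follows from the moduli of continuity in the definition of $\cU$.

\emph{Condition (ii): the inner change.} Put $z_0=\gamma^w(\tau)$, $\Delta=y\phi_\tau'(iy)$ and $\tilde\phi_u=f^{\tilde w}_{-1,u}$, so that
\[
f_{t+Ru}(\sqrt R\,z)=G(\tilde\phi_u(z)),\qquad u\ge-1,\ z\in\H .
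\]
Let $|u|\le My^2$, and let $z\in\H$ with $|z|\le My$. If $u\le-r$, then $\tilde\phi_u=\phi_u$. If $u>-r$, then
\[
\phi_u(z)=\phi_\tau(\zeta),\qquad\tilde\phi_u(z)=\phi_\tau(\tilde\zeta),\qquad\text{where }\ \zeta=f^w_{\tau,u}(z),\quad\tilde\zeta=f^{\tilde w}_{\tau,u}(z).
\]
For $u\geq r$ we have $f^w_{r,u}(z)=f^{\tilde w}_{r,u}(z)$, and by \eqref{basic} both $\zeta$ and $\tilde\zeta$ are within $Cn^2\sqrt r$ of this point. For $|u|<r$ both are within $Cn^2\sqrt r$ of $z$. Now $n^2\sqrt r\le n^2e^{-\sqrt n/2}y$, and \eqref{basic} also gives $|\zeta|,|\tilde\zeta|\le M'y$. Since $\sigma$ is good, for large $n$ we obtain
\[
|\tilde\phi_u(z)-\phi_u(z)|\le\eta|\Delta|,\qquad|\tilde\phi_0(z)-\phi_\tau(z)|\le\eta|\Delta| .
\]
As $z\to0$, the point $\phi_u(z)$ tends to $\gamma^w(u)$, which is within $\eta|\Delta|$ of $\gamma^w(\tau+u)$. Also $\tilde w(u)$ is within $2\eta y$ of $w(\tau+u)-w(\tau)$. Thus, before $G$ is applied, the rescaled objects differ by at most $2\eta$. In particular the new curve and map take their values within $(\Lambda+1)|\Delta|$ of $z_0$.

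\emph{Condition (ii): the outer change.} By the Schwarz lemma and \eqref{basic}, $y'|\phi_\tau'(iy')|\le\sqrt{1+2a}$ for all $y'\le1$. The good values in $[0,2\delta n]$ have measure greater than $\delta n$. Repeated use of \eqref{halve} therefore gives $|\Delta|\le Ce^{-cn}$, with $c=c(\delta,\varrho)>0$. By the distortion theorem,
\[
\frac{G(z_0+\Delta\xi)-G(z_0)}{\Delta\,G'(z_0)}=\xi+O(K\Lambda^2e^{-cn}),\qquad|\xi|\le\Lambda+1 .
\]
For large $n$ the error is less than $\eta$, and the proof is complete.
\end{proof}

\subsection{Self-similar driving functions}

\begin{proposition}\label{prop:Q}
Let $Q$ be admissible. The limit $m_Q$ in Theorem~\ref{thm:entropy} exists, and
\[
\chi(m_Q)=\tfrac12-a\,\E_Q[\Re z_*^{-2}],\qquad I(m_Q)\ge\cH(Q).
\]
If $\cH(Q)<\infty$, then $m_Q$ has cost at most $\cH(Q)$.
\end{proposition}
\begin{proof}
\emph{The limit.} Put $z_R=f_{-R,0}(0)$. In the interior case let $\Omega_R=\H$. In the boundary case let $\Omega_R=\C\setminus(-\infty,\xi_R]$, where $\xi_R$ is the infimum of the points that survive from $-R$ to $-\infty$. Then $z_R\in\Omega_R$, every $f_{-R',-R}$ with $R'>R$ is univalent in $\Omega_R$, and the law of $R^{-1/2}(\Omega_R,z_R)$ does not depend on $R$.

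Let $X^R_u$ be the picture at time $u$ of the chain started at $-R$, and fix $M$. By scaling and continuity, the points $f_{-R,u}(0)$ and $f_{-R,0}(z)$ with $|u|,|z|\le2M$ lie within $o(\sqrt R)$ of $z_R$, in probability as $R\to\infty$. By the distortion theorem, replacing $R$ by $R'>R$ changes $X^R_0$ on $\{|u|,|z|\le M\}$ by a relative error that tends to $0$ in probability, uniformly in $R'$. Hence $X^R_0$ converges in probability to a picture $X^\infty(w)$. Its law $m_Q$ is invariant.

For fixed $R$, admissibility gives $X^R_u\to X^R_0$ as $u\uparrow0$, and the distortion bound applies for $u$ close to $0$ as well. So $X^R_u\to X^\infty$ in probability as $R\to\infty$ and $u\uparrow0$ jointly. Now $S_\sigma X^1_u(w)=X^{e^\sigma}_{ue^\sigma}(S_\sigma w)$, where $S_\sigma$ acts on paths by Brownian scaling. By the ergodic theorem, both $L_n(X^1_0)$ and $L_n(X^1_{-r})$ converge to $m_Q$ in probability, where $r=e^{-n}$ and $n\to\infty$ through the reals.

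\emph{The exponent.} We have $\log|f_{-1,-r}'(z_r)|=a\int_r^1\Re z_u^{-2}\,du$, and $z_u/\sqrt u$ is stationary in $\log u$. By the distortion theorem in $\Omega_r$ and scaling, the differences $\log|f_{-1,0}'(i\sqrt r)|-\log|f_{-1,-r}'(z_r)|$ are tight. So \eqref{cocycle} gives
\[
\frac an\int_r^1\Re z_u^{-2}\,du\longrightarrow\frac12-\chi(m_Q)\qquad\text{in probability.}
\]
The formula for $\chi(m_Q)$ follows from the ergodic theorem once we know that $\E_Q|z_*|^{-2}<\infty$. In the boundary case this holds because the integrand is positive and the limit is finite. In the interior case it follows in the same way from $a\int_r^1|z_u|^{-2}du=\log(\Im z_1/\Im z_r)$, since the right side is $n/2$ up to a tight error.

\emph{The cost.} Let $\ee,\delta>0$. If $K$ is large, then for all large $n$ the pair $(w,-r)$ is an $(n,\ee,K)$-model with $Q$-probability at least $1-\delta$. For (c) in the boundary case, note that $z_r$ survives from $-r$ to $-1$ and arrives at $z_*$, and that the law of $z_r/\sqrt r$ is fixed. The entropy inequality now gives
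\[
(1-\delta)\log\bigl(1/W(n,\ee,K)\bigr)\le D_n(Q)+\log2,
\]
so $m_Q$ has cost at most $\cH(Q)$.

\emph{The bound on $I$.} Let $\alpha<\cH(Q)$. By the variational formula for relative entropy, there are an integer $k$ and a bounded continuous function $\Phi$ of the increments on $\pm[e^{-k},1]$ such that $\E_Q\Phi>k\alpha$ and $e^\Phi$ has Wiener mean $1$. For Brownian $w$ and fixed $\sigma$, the variables $\Phi(S_{\sigma+jk}w)$, $j\ge0$, are independent. Jensen's inequality, applied to the average over $\sigma\in[0,k]$, gives
\[
\E\exp\left\{\frac1k\int_0^s\Phi(S_\sigma w)\,d\sigma\right\}\le C .
\]
By Lemma~\ref{lem:glue}(i), for small $\ee$ and large $s$ the event in \eqref{rate} implies $\int\Phi\,dL_s(X_{1+e^{-s}})>k\alpha$. This has probability at most $Ce^{-\alpha s}$.
\end{proof}

\section{Correlation estimate}

We use the second moment method in the following standard form, see \cite{Bef}. Let $E_N$ be decreasing random compact subsets of a bounded interval. Suppose that for some $q_N>0$, some $\alpha<1$, and all $t,t'$ in the interval,
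\begin{equation}\label{second}
\PP\{t\in E_N\}\ge cq_N,\qquad\PP\{t,t'\in E_N\}\le Cq_N^2|t-t'|^{-\alpha}.
\end{equation}
Then for every $\alpha'>\alpha$, the set $\bigcap_NE_N$ has dimension greater than $1-\alpha'$ with positive probability. Indeed, the measures $q_N^{-1}1_{E_N}dt$ have expected mass bounded below, and bounded expected energy in each dimension less than $1-\alpha$.

Let $U$ be an open ball for $d$, and let $\alpha\in(0,1)$. A \emph{seed for $(U,\alpha)$} consists of numbers $\ell,C_0\geq1$ and a set $\mathcal G$ of paths on $[0,3]$ of positive Wiener measure, with the following property. Call a pair $(T,R)\in\cZ\times(0,1]$ a \emph{success} if the path $R^{-1/2}(B_{T+R\,\cdot}-B_T)$ is in $\mathcal G$. For every success there is a probability measure $\mu$ on $[T,T+3R]$ such that:
\begin{enumerate}[(A)]
\item $\mu(J)\le C_0(|J|/R)^{1-\alpha}$ for every interval $J$;
\item $L_\ell(S_{j\ell-\log R}X_t)\in U$ for all $t\in\operatorname{supp}\mu$ and all integers $j\ge0$;
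\item in the boundary case, $\operatorname{supp}\mu$ consists of collision times.
\end{enumerate}
Since $U$ is convex, $\ell$ may be replaced by any of its multiples.

\begin{proposition}\label{prop:seed}
If $m\in U$ has cost at most $\alpha_0$ and $\alpha_0<\alpha<1$, then there is a seed for $(U,\alpha)$.
\end{proposition}
\begin{proof}
Choose $\delta$ such that $U$ contains the ball of radius $7\delta$ about $m$. Let $\ee$ be given by Lemma~\ref{lem:glue}, and decrease it so that $\alpha_1:=\alpha_0+2\ee<\alpha$. Take $K$ from the definition of cost. For arbitrarily large $n$ there is a compact set of increments on $\pm[r,1]$, all coming from $(n,\ee,K)$-models, of probability at least $\frac12e^{-(\alpha_0+\ee)n}$.

We also need a \emph{connector}. This is a compact set of increments on $\pm[1/e,1]$, of positive probability, on which $e^{-1/2}/(2K)$ survives from $-1/e$ to $-1$ and arrives in $(K,\infty)$. It exists because this condition defines a non-empty open set of paths, and it does not depend on $n$.

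Put $\ell=n+1$. Let $A$ be the event that the increments on $\pm[r,1]$ lie in the first compact set, and that those on $\pm[r/e,r]$ lie, after Brownian scaling, in the connector. For $n$ large, $q:=\PP(A)\ge e^{-\alpha_1\ell}$.

Let $b$ be a Brownian motion on $[0,3]$, and write $r_j=e^{-j\ell}$. For $t\in[1,2]$ let $A_j(t)$ be the event that $S_{j\ell}(b_{t+\cdot}-b_t)\in A$. It depends only on the increments on $t\pm[r_{j+1},r_j]$. Let $A_{-1}(t)$ be the event that $1/(2K)$ survives from $t-1$ to $0$ without going below $1/(4K)$. Its probability is bounded below. The sets
\[
E_N=\{t\in[1,2]:\ A_j(t)\text{ holds for }-1\le j<N\}
\]
are compact and decreasing. By independence, $\PP\{t\in E_N\}\ge cq^N$.

Suppose that $2r_k\le|t-t'|<2r_{k-1}$. The events $A_j(t')$ with $j\ge k$ depend only on the increments within distance $r_k$ of $t'$. That interval lies at distance between $r_k$ and $r_{k-2}$ from $t$. So these events are independent of the $A_j(t)$ with $j\geq0$ and $j\ne k-1,k-2$. Hence
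\[
\PP\{t,t'\in E_N\}\le q^{2N-k-2}\le Cq^{2N}|t-t'|^{-\alpha_1}.
\]
By \eqref{second} and Frostman's lemma, there is $C_0$ such that with positive probability $E=\bigcap_NE_N$ carries a probability measure giving mass at most $C_0|J|^{1-\alpha}$ to each interval $J$. Let $\mathcal G$ be this event. For a success $(T,R)$, let $\mu$ be the image of this measure under $t\mapsto T+Rt$. Then (A) holds.

Fix $t\in E$. By the connector and property (c) of models, in the boundary case the point $\sqrt{r_{j+1}}/(2K)$ survives from $t-r_{j+1}$ to $t-r_j$ and arrives in $[\sqrt{r_j}/K,\infty)$. By induction, and by $A_{-1}(t)$,
\begin{equation}\label{survive}
\sqrt{r_j}/(2K)\ \text{ survives from $t-r_j$ to $0$, for every }j\ge0 .
\end{equation}
The corresponding solutions increase with $j$. By \eqref{real} they converge to a positive solution on $[0,t)$ with $z_u\le b_t-b_u$. So $t$ is a collision time for $b$. Since $T\in\cZ$, it follows that $T+Rt$ is a collision time for $B$. This is (C).

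For (B) we apply Lemma~\ref{lem:glue}(ii) at the time $T+Rt$ and the scale $Rr_j$. By property (b) of models and compactness of the connector, the path $\tilde w$ is bounded on $[-r,r]$ by $Cn\sqrt r\le n^2\sqrt r$. In the interior case the disc in the lemma lies in $\H$. In the boundary case, \eqref{survive} and $T\in\cZ$ show that $G$ is univalent in $\C\setminus(-\infty,1/(2K)]$, which contains the disc. Finally $d(L_\ell,L_n)\le1/\ell<\delta$, and (B) follows.
\end{proof}

\section{Dimension spectrum}

Fix a countable base of open balls for $d$.

\subsection{Upper bound on dimension}
Consider the pairs $(U,\alpha)$, with $U$ in the base and $\alpha$ rational, such that almost surely the set
\[
\Theta_U=\{t\in\cT:\ L_s(X_t)\in U\text{ for all large }s\}
\]
has dimension at most $(1-\alpha)^+$ and is empty if $\alpha>1$. We work on the event of probability one that this holds for all such pairs.

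\begin{lemma}\label{lem:upper}
Let $m\in\cM$, and let $\alpha<I(m)$ be rational. Then $(U,\alpha)$ is such a pair for every sufficiently small basic ball $U\ni m$.
\end{lemma}
\begin{proof}
There is $\ee$ such that, for every $K$, the probability in \eqref{rate} is at most $e^{-\alpha s}$ for all large integers $s$. Let $U$ lie within distance $\ee/2$ of $m$. Cover $[1/N,N]$ by $O(e^s)$ intervals of the form $[u,u(1+e^{-s})]$. Brownian scaling by $u$ changes $L_s$ by $O(1/s)$, and changes $K$ by a bounded factor. So the expected number of these intervals containing some $t\in\cT_K$ with $L_s(X_t)\in U$ is $O(e^{(1-\alpha)s})$. Summing over $s$, and then taking the union over $N$ and $K$, proves the lemma.
\end{proof}

In particular $\Theta(\{m\})=\emptyset$ if $I(m)>1$. Now let $\cA\subset\cM$ and $\delta>0$. For each $m\in\cA$ choose a rational $\alpha<I(m)$ close to $\min\{I(m),1\}$. Then choose a ball $U\ni m$ as in Lemma~\ref{lem:upper}, on which the integral of $\psi$ is close to $\chi(m)$. By \eqref{cocycle} and Lemma~\ref{lem:transfer}, we can do this so that
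\[
\hdim\gamma(\Theta_U)\le\frac{(1-I(m))^+}{\chi(m)}+\delta .
\]
Only countably many balls occur, and the sets $\Theta_U$ cover $\Theta(\cA)$. This proves the upper bound in Theorem~\ref{thm:main}.

\subsection{Lower bound on dimension}
For each basic ball $U$ and each rational $\alpha\in(0,1)$, fix a seed if one exists. Put $R_k=2^{-k-\sqrt k}$. A \emph{$k$-cluster} is a set of $k^2+2$ points of $\cZ\cap[0,k]$ at mutual distance at least $3R_k$.

\begin{lemma}\label{lem:ubiq}
Almost surely, for each of these seeds and all large $k$, the convex hull of every $k$-cluster contains an interval $[T,T+3R_k]$ such that $(T,R_k)$ is a success.
\end{lemma}
\begin{proof}
For $u\in R_k\mathbb Z\cap[0,k]$ define stopping times
\[
\tau_1=\min\bigl(\cZ\cap[u,\infty)\bigr),\qquad \tau_{j+1}=\min\bigl(\cZ\cap[\tau_j+3R_k,\infty)\bigr).
\]
By the strong Markov property, the probability that no $(\tau_j,R_k)$ with $j\le k^2$ is a success equals $(1-\PP(\mathcal G))^{k^2}$. This is summable over $u$ and $k$. Given a cluster, take for $u$ the first grid point to the right of its smallest point. Then $\tau_j$ is at most the $(j+1)$st point of the cluster, and the claim follows.
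\end{proof}

\begin{proposition}\label{prop:lower}
Almost surely, $\hdim\Theta(\{m\})\ge1-\alpha$ for every $\alpha\in[0,1)$ and every $m\in\cM$ of cost at most $\alpha$.
\end{proposition}
\begin{proof}
We fix a path $B$ for which Lemma~\ref{lem:ubiq} holds, and we fix $m$ and $\alpha$. By Proposition~\ref{prop:seed}, our list contains seeds for pairs $(U_i,\alpha_i)$, where $U_i\ni m$ has radius tending to $0$ and $\alpha_i\to\alpha$. Denote their constants by $\ell_i$ and $C_i$. We may assume $\ell_i\to\infty$. Choose increasing integers $k_i$ such that Lemma~\ref{lem:ubiq} holds for the $i$th seed when $k\ge k_i$, and such that
\begin{equation}\label{slow}
\sum_{j\le i}(\ell_j+\log C_j)=o(k_i).
\end{equation}

Let $E\subset\cZ$ be compact. Call a half-open dyadic interval $J$ of generation $k$ \emph{rich for $E$} if $J\cap E$ contains a $k$-cluster. If $k$ is large and $J$ is not rich, then $J\cap E$ is covered by $Ck^2$ dyadic intervals of generation $k+\lfloor\sqrt k\rfloor$. Iterating, we see that the points of $E$ that lie in only finitely many rich intervals form a set of dimension $0$. By (A), this set is null for any measure given by a seed.

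\emph{The construction.} We choose a random time $t$ in stages. Put $n_1=k_1$, and let $\mu_1$ come from a success $(T,R_{n_1})$ for the first seed. In the boundary case one exists almost surely at every dyadic generation, because $\cZ$ is unbounded. In the interior case we enlarge $k_1$ and use Lemma~\ref{lem:ubiq} to find one with $\gamma[T,T+3R_{n_1}]\subset\H$.

Suppose that $n_i$ and $\mu_i$ have been chosen, and let $E_i=\operatorname{supp}\mu_i$. Sample a point from $\mu_i$. Let $J_{i+1}$ be the largest dyadic interval that contains it, is rich for $E_i$, and has generation
\[
n_{i+1}\ge\max\{k_{i+1},(i+2)n_i\}.
\]
Select a cluster in $J_{i+1}\cap E_i$, and a success $(T,R_{n_{i+1}})$ for the next seed within its convex hull. Both selections are made by a deterministic rule. Let $\mu_{i+1}$ be the measure of this success, and let $t_i$ be the smallest point of the cluster.

The convex hulls of the clusters are nested and shrink to a time $t$, and
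\begin{equation}\label{close}
t\in J_{i+1},\qquad t_i\in E_i,\qquad0\le t-t_i\le2^{-n_{i+1}}.
\end{equation}
Let $\nu$ be the law of $t$.

\emph{The dimension of $\nu$.} Let $J\ni t$ be dyadic of generation $n\in[n_i,n_{i+1}]$, with $i\geq2$. The intervals that can be selected at a given stage are disjoint. So by (A) and \eqref{slow},
\[
\nu(J)\le\mu_{i-1}(J_i)\,\mu_i(J)\le C_{i-1}C_i\left(\frac{2^{-n_i}}{R_{n_{i-1}}}\right)^{1-\alpha_{i-1}}\left(\frac{2^{-n}}{R_{n_i}}\right)^{1-\alpha_i}\le2^{-(1-\alpha-o(1))n}.
\]
Thus $\nu$ has no atoms, and every set of full $\nu$-measure has dimension at least $1-\alpha$.

\emph{The statistics at $t$.} Divide the range $-\log R_{n_i}\le\sigma\le n_{i+1}\log2$ into consecutive blocks of length $\ell_i$ and a remainder. By (B), the average of $\delta_{S_\sigma X_{t_i}}$ over each block lies in $U_i$. By \eqref{close} and Lemma~\ref{lem:glue}(i), the averages of $\delta_{S_\sigma X_t}$ over these blocks tend to $m$, uniformly as $i\to\infty$. For $n_i\log 2\le s\le n_{i+1}\log 2$, the part of $[0,s]$ not covered by complete blocks has length at most $n_1+\sum_{j\le i}(\sqrt{n_j}+\ell_j)=o(s)$. Hence $L_s(X_t)\to m$.

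In the interior case $\gamma(t)\in\H$ by the choice of the first success. In the boundary case $t$ is a limit of collision times. Since $x\mapsto T_x$ is monotone, all but countably many such limits are themselves collision times. In both cases $t\in\Theta(\{m\})$ for $\nu$-almost every $t$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:entropy}]
By Lemma~\ref{lem:cost}, Proposition~\ref{prop:lower} and Lemma~\ref{lem:transfer}, almost surely
\[
\hdim\gamma(\Theta(\{m\}))\ge(1-I(m))^+/\chi(m)\qquad\text{for all }m\in\cM .
\]
Together with the upper bound this proves Theorem~\ref{thm:main}.

By Proposition~\ref{prop:Q}, the denominator in \eqref{formula} is $\chi(m_Q)$. The upper bound in \eqref{formula} follows from Theorem~\ref{thm:main} and $I(m_Q)\ge\cH(Q)$. If $\cH(Q)<1$, then $m_Q$ has cost at most $\cH(Q)$, and the lower bound follows from Proposition~\ref{prop:lower} and Lemma~\ref{lem:transfer}.
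\end{proof}

\section{Euclidean collision angles}

In this section we prove Theorem~\ref{thm:angle}. A monotonicity property takes the place of gluing. Write $p=p_\theta$. Let $A(x,\ee)$ be the event that $\gamma$ comes within distance $\ee$ of $x$ before entering $\Sigma_x$. Its probability is $p(\ee/x)$.

\subsection{One-point estimate}
Let $t<T_x$. The functions $\arg(h_t(z)-h_t(x))$ and $\arg(z-x)$ are harmonic on $f_t(\H)$, with values in $(0,\pi)$. Both vanish on $(x,\infty)$, and the first equals $\pi$ on the rest of the boundary. By the maximum principle the first is the larger, so
\begin{equation}\label{mono}
f_t(\Sigma_{h_t(x)})\subset\Sigma_x .
\end{equation}

Let $\tau$ be a stopping time. On the event that $\tau<T_x$ and $\dist(x,\gamma[0,\tau])\ge r$, we claim that
\begin{equation}\label{markov}
\PP\{A(x,\ee)\mid\mathcal F_\tau\}\le p(16\ee/r).
\end{equation}
This is trivial if $16\ee\ge r$. Otherwise, $h_\tau$ is univalent on $\D(x,r)$ and omits $0$ there. So $h_\tau(x)\ge rh_\tau'(x)/4$, while $\D(x,\ee)$ is mapped into $\D(h_\tau(x),4\ee h_\tau'(x))$. The claim follows from \eqref{mono}, the domain Markov property and scaling.

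Stopping the curve at distance $r<1$ from $1$ gives $p(\ee r)\le p(r)p(16\ee)$ for $\ee\le1$. Thus the monotone function $\ee\mapsto p(16\ee)$ is submultiplicative on $(0,1]$, and $\lambda=\lambda(\theta)$ exists.

\subsection{The dimension}
Let $V^\circ$ be the set of $x\in V_\theta$ with $\gamma[0,T_x]\cap\Sigma_x=\emptyset$. By \eqref{mono}, $V_\theta$ is covered by the images under $f_u$, $u$ rational, of the sets $V^\circ$ of the chains restarted at time $u$, restricted to $(O_u,\infty)$. These maps are analytic there, so it suffices to treat $V^\circ$. The dimension of $V^\circ\cap(0,x)$ is monotone in $x$ and $\mathcal F_{T_x}$-measurable, and its law does not depend on $x$. As in \cite{ABV}, Blumenthal's law shows that $\hdim V^\circ$ is almost surely constant.

If $V^\circ$ meets $[x-\ee,x]$, then $A(x,\ee)$ occurs. This gives the upper bound on the dimension, and emptiness when $\lambda>1$.

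Now let $\lambda<\alpha<1$. Since $\ee^{-\alpha}p(\ee)\to\infty$, there are $\ee_N\downarrow0$ at which this function is at least half of its supremum over $[\ee_N,\infty)$. This selection, which is the idea of Pliss's lemma, gives
\[
p(\ee_N/r)\le2r^{-\alpha}p(\ee_N),\qquad0<r\le1 .
\]
Let $E_N$ be the set of $x\in[1/2,1]$ for which $A(x,\ee_N)$ occurs. These sets decrease. They are compact, because the hitting times involved are at most $T_1$ and the condition $z\in\Sigma_x$ is open in $x$. Their intersection lies in $V^\circ$, and $p(\ee_N)\le\PP\{x\in E_N\}\le4p(\ee_N)$.

Let $x<x'$, and stop the curve when it comes within $\ee_N$ of $x$. On $A(x,\ee_N)$ it has not entered $\Sigma_x$. So it has not swallowed $x'$, and it is at distance at least $c(x'-x)$ from $x'$, with $c=c(\theta)>0$. By \eqref{markov},
\[
\PP\{x,x'\in E_N\}\le4p(\ee_N)\,p\left(\frac{16\ee_N}{c(x'-x)}\right)\le Cp(\ee_N)^2(x'-x)^{-\alpha}.
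\]
The lower bound follows from \eqref{second}.

\subsection{The exponent}
\emph{The case $\kappa=6$.} The map $z\mapsto1-(1-z)^{\pi/(\pi-\theta)}$ sends $\H\setminus\overline{\Sigma}_1$ onto $\H$ and fixes $0$, $1$ and $\infty$. By locality \cite{LSW1}, the image of $\gamma$ stopped on $\overline\Sigma_1$ is, up to a time change, an SLE$_6$ stopped on $[1,\infty)$. For $4<\kappa<8$ we have $\PP\{\dist(1,\gamma)\le\ee\}\asymp\ee^{4a-1}$ \cite{AK}, and this distance is attained by time $T_1$. So SLE$_6$ comes within $\ee$ of $1$ before meeting $\overline\Sigma_1$ with probability comparable to $\ee^{\pi/(3(\pi-\theta))}$. Now $p_\theta(\ee)$ lies between this probability for $\theta$ and the same probability for any smaller angle. This gives the formula for $\lambda$.

\emph{Small angles.} Put $\nu_0=(4a-1)^+$. The estimate just quoted gives $\lambda\ge\nu_0$, and we must show that $\lambda(\theta)\to\nu_0$ as $\theta\to0$. We use the following facts from \cite[Section 2.2]{ABV}. The quantity $C_t(x)=(h_t(x)-O_t)/h_t'(x)$ is within a factor $4$ of $\dist(x,\gamma[0,t])$. Write $Y=h_t(1)$ and $A=1-O/Y$. In the time $ds=(Y-O)\,dt/(OY^2)$ we have $C(1)=e^{-as}$. After weighting by the martingale $e^{a\nu_0s}A_s^{\nu_0}$, which is constant for $\kappa\ge8$,
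\[
dA=\bigl(1-2a+\nu_0-(1-a+\nu_0)A\bigr)\,ds+\sqrt{A(1-A)}\,dW .
\]
This diffusion is positive recurrent and does not reach $0$. Hence there is $c>0$ with the following property. For each large $L$ there is $\delta>0$ such that, from any starting point in $[1/2,1]$, with probability at least $c$ we have $A\ge\delta$ on $[0,L]$ and $A_L\ge1/2$. Iterating and removing the weight,
\begin{equation}\label{stay}
\PP\{A\ge\delta\text{ on }[0,s]\}\ge c^{1+s/L}e^{-a\nu_0s}.
\end{equation}

We show that on this event the curve avoids a sector whose angle depends only on $\delta$. Let $x>1$ and $Y'=h_t(x)$. The Loewner equation gives
\[
\frac{d}{ds}\log\frac{Y'-Y}{Y-O}=a\,\frac{(Y'-O)Y}{Y'(Y-O)}\ge a,\qquad
-\frac{d}{ds}\log C(x)=a\,\frac{(Y'-O)Y^2}{(Y-O)Y'^2}\le\frac{aY}{AY'} .
\]
The first inequality yields $Y'/Y\ge\delta(x-1)e^{as}$. The right side of the second is then at most $a\delta^{-2}e^{-as}/(x-1)$. Up to the first time at which $e^{-as}\le8(x-1)$, the curve stays at distance at least $x-1$ from $x$. After that time, $\log C(x)$ decreases by at most $8\delta^{-2}$ in total.

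So the curve avoids $\D(x,c_\delta(x-1))$ for every $x>1$, and hence avoids $\Sigma_1$ for some $\theta=\theta(\delta)>0$. By \eqref{stay}, $\lambda(\theta)\le\nu_0+\log(1/c)/(aL)$. Since $\lambda$ is non-decreasing in $\theta$, letting $L\to\infty$ completes the proof of Theorem~\ref{thm:angle}. \qed

\end{document}
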